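\documentclass{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\title{\bf A Characterisation of the Moufang Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\proof{\noindent{\it Proof.} $\,$}
\newcommand{\eop}{\hfill $\Box$ \vspace{1ex}}
\newcommand{\ol}{\overline}
\newcommand{\op}{^{\rm op}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{problem}{Problem}

\begin{document}
\maketitle

\begin{abstract}
We prove that every half Moufang generalized polygon is a Moufang polygon. This was known for finite polygons and for quadrangles. It follows that half Moufang $n$-gons exist only for $n=4,6,8$, and that the classification of Tits and Weiss needs the Moufang condition for only one of the two kinds of roots.
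\end{abstract}

\section{Introduction}

This paper contributes to the programme of recognising the Moufang polygons from weak hypotheses on their automorphisms. The background can be found in \cite{TW} and \cite{VM}.

A {\em generalized $n$-gon} is a bipartite graph of diameter $n$ and girth $2n$. We always assume that it is thick, i.e.\ that every vertex has at least three neighbours. The vertices in the two classes are called points and lines. Paths do not backtrack, and a {\em root} is a path $(x_0,\dots,x_n)$ of length $n$. Its {\em root group} consists of the automorphisms which fix all neighbours of each of $x_1,\dots,x_{n-1}$. The root is {\em Moufang} if this group is transitive on the neighbours of $x_0$ other than $x_1$, and the polygon is Moufang if all its roots are. For even $n$ a root is either a {\em point root}, joining two points, or a {\em line root}, joining two lines. The polygon is {\em half Moufang} if all roots of one kind are Moufang. The question we study is this.

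\begin{problem}
Is every half Moufang polygon a Moufang polygon?
\end{problem}

Thas, Payne and Van Maldeghem \cite{TPV} showed that this is so for finite quadrangles. For finite hexagons and octagons it follows from work of Buekenhout and Van Maldeghem \cite{BV}, which uses the classification of the finite simple groups. Tent \cite{T1} proved it for all quadrangles; see also \cite{HV}. Tent and Van Maldeghem \cite{TV} treated arbitrary $n$ under the extra hypothesis that the given root groups consist of central elations. To our knowledge the problem was otherwise open for every even $n\geq 6$. We settle it in general.

\begin{theorem}
\label{main}
Let $n\geq 4$ be even. Then every half Moufang generalized $n$-gon is a Moufang polygon.
\end{theorem}

Moufang $n$-gons exist only for $n=3,4,6,8$, and they are all known \cite{TW}. This gives the following consequence.

\begin{corollary}
A half Moufang generalized $n$-gon has $n\in\{4,6,8\}$ and is one of the polygons in the classification of Tits and Weiss.
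\end{corollary}

In Section 2 we show that an infinite half Moufang polygon has infinite root groups, and deduce that the geometry opposite a line is connected. For finite polygons connectedness is, with small exceptions, a theorem of Brouwer \cite{Br}. In Section 3 we show that the group which a root group induces on the lines through a point depends only on the first edge of the root. An independence statement of this kind is also central to the quadrangle case \cite{T1,HV}. In Section 4 we construct the missing root groups. The proof for infinite polygons uses no classification theorem.

\section{Basic Results}

From now on $n\geq 6$ is even and $\Gamma$ is a generalized $n$-gon in which all point roots are Moufang. Let $G$ be its group of type-preserving automorphisms, acting on the right. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Longer commutators are left-normed.

Let $\Gamma(x)$ be the set of neighbours of a vertex $x$. An element of $G$ is {\em trivial at $x$} if it fixes $\Gamma(x)$ pointwise. We write $K(x_1,\dots,x_k)$ for the group of elements trivial at each of $x_1,\dots,x_k$. Vertices at distance $n$ are {\em opposite}, and an {\em apartment} is a cycle of length $2n$. If a point $y$ and a line $L$ have distance $n-1$, then $y_L$ denotes the point of $L$ nearest to $y$.

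\begin{fact}[{\cite[Chapter 3]{TW}, \cite{VM}}]
\label{basic}
\begin{itemize}
\item[(i)] Paths of length at most $n$ are geodesics, vertices at distance less than $n$ are joined by a unique geodesic, and a path of length $n+1$ lies in a unique apartment.
\item[(ii)] If $x$ and $y$ are opposite, then being at distance $n-2$ is a bijection between $\Gamma(x)$ and $\Gamma(y)$. All points have the same valency, and so do all lines.
\item[(iii)] An automorphism which fixes an apartment pointwise and is trivial at two adjacent vertices of it is the identity.
\end{itemize}
\end{fact}

Thus an element which is trivial at $n$ consecutive vertices of a path is the identity. Also, a root group $K(x_1,\dots,x_{n-1})$ acts freely on $\Gamma(x_0)\setminus\{x_1\}$ for {\em every} $x_0\in\Gamma(x_1)\setminus\{x_2\}$. For point roots this action is regular.

\begin{fact}[Hall \cite{Ha}]
\label{hall}
Let $H=H_0\geq H_1\geq\dots\geq H_m=1$ be a chain of subgroups. A group $A$ of automorphisms of $H$ with $[H_i,A]\leq H_{i+1}$ for all $i<m$ is nilpotent.
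\end{fact}

For non-empty finite sets $\alpha,\beta$ of positive integers write $\alpha<\beta$ if $\max\alpha<\min\beta$.

\begin{fact}[Hindman \cite{Hi}]
\label{hindman}
If the non-empty finite sets of positive integers are coloured with finitely many colours, then there are sets $\alpha_1<\alpha_2<\cdots$ all of whose non-empty finite unions have the same colour.
\end{fact}

Given $a_1,a_2,\ldots\in G$, let $a_\alpha$ be the product of the $a_i$ with $i\in\alpha$, taken in increasing order. Call the sequence {\em proper} if $a_\alpha\neq 1$ for all non-empty $\alpha$. Every infinite group contains an infinite proper sequence, since each new term has to avoid only finitely many values. We shall combine the next lemma with Fact \ref{hindman}, in the way familiar from polynomial recurrence \cite{BFM}.

\begin{lemma}
\label{cube}
Let $[g,a_1,\dots,a_d]=1$, where $d\geq 1$. Suppose that $g$ and all $g^{a_\alpha}$ fix a vertex $x$, and that the elements $g^{a_\alpha}$ with $\emptyset\neq\alpha\subseteq\{1,\dots,d\}$ all induce the same permutation $\sigma$ on $\Gamma(x)$. Then $g$ induces $\sigma$ as well.
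\end{lemma}

\proof By induction on $d$, the commutator is a product of factors $(g^{a_\alpha})^{\pm1}$, one for each $\alpha\subseteq\{1,\dots,d\}$, whose exponents sum to $0$. On $\Gamma(x)$ this gives $\sigma^i g^{\epsilon}\sigma^j=1$ with $\epsilon=\pm1$ and $i+j=-\epsilon$. \eop

If one of $g,h$ is trivial at $x$ and the other fixes $x$, then $[g,h]$ is trivial at $x$. We use this constantly.

\begin{lemma}
\label{descent}
Let $U$ be the root group of a root $(x_0,\dots,x_n)$ of either kind, and let $a_1,a_2,\ldots\in U$.
\begin{itemize}
\item[(i)] If $g\in K(x_0)$, then $[g,a_1,\dots,a_{n-1}]=1$.
\item[(ii)] If $g\in K(x_1)$, then $[g,a_1,\dots,a_{n-2}]\in U$.
\item[(iii)] $U$ is subnormal in $K(x_1)$.
\item[(iv)] If $x_0$ is a point, then $U$ is nilpotent.
\end{itemize}
\end{lemma}

\proof For $0\leq i\leq j\leq n-2$ we have $[K(x_i,\dots,x_j),U]\leq K(x_i,\dots,x_{j+1})$, and the latter group is normal in $K(x_i,\dots,x_j)$. This gives (i), (ii) and (iii).

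By Fact \ref{hall}, (iv) follows if $U$ acts faithfully on $K(x_0)$. Suppose that $1\neq u\in U$ centralizes $K(x_0)$. Extend the root backwards by $x_{-1},x_{-2},\dots$ and choose $v\neq1$ in the point root group $K(x_1,x_0,\dots,x_{3-n})$. As $x_{-1}^u\neq x_{-1}$, the element $v=v^u$ is trivial at all vertices of the path $(x_{3-n},\dots,x_{-1},x_0,x_{-1}^u,\dots,x_{3-n}^u)$. There are $2n-5\geq n$ of them, so $v=1$, a contradiction. \eop

\begin{lemma}
\label{side}
Let $(x_0,\dots,x_{n+1})$ be a path starting at a point, let $u\in K(x_1,\dots,x_{n-1})$ and let $N\in\Gamma(x_2)\setminus\{x_1,x_3\}$. Then $u$ acts on $\Gamma(N)$ like some element of the root group of the line root $(N,x_2,\dots,x_{n+1})$.
\end{lemma}

\proof Choose $a\in K(x_3,\dots,x_{n+1})$ with $x_1^a=N$. Then $u^a$ is trivial at $N$, while $[u,a]\in K(x_2,\dots,x_n)$ and $u=u^a[u,a]^{-1}$. \eop

\begin{lemma}
\label{trans}
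Let $L$ and $M$ be distinct lines through a point $p$. The stabilizer of $L$, $p$ and $M$ is transitive on $\Gamma(L)\setminus\{p\}$. The group $G$ is transitive on the edges of $\Gamma$.
\end{lemma}

\proof Fix a third line $N$ through $p$ and a point $r\neq p$ on $N$. For $t\in\Gamma(L)\setminus\{p\}$, an apartment through $(t,L,p,N,r)$ contains a point $y$ opposite $p$ with $y_L=t$ and $y_N=r$. The root group of $(p,M,\dots,y)$ contains an element which maps $L$ to $N$, and hence $t$ to $r$. Composing one such element with the inverse of another proves the first claim. Now every vertex stabilizer $G_x$ is transitive on $\Gamma(x)$, which gives the second. \eop

\begin{proposition}
\label{infinite}
If\/ $\Gamma$ is infinite, then the root groups of point roots are infinite.
\end{proposition}

\proof Suppose not. Then points have finite valency and lines have infinite valency.

For a set $X$ of vertices let $X^+$ consist of $X$ and all neighbours of its members, and let $G_{(X)}$ be the pointwise stabilizer of $X$. Say that a vertex is {\em bound by $X$} if its orbit under $G_{(F)}$ is finite for some finite $F\subseteq X^+$. If $v$ is bound by $Y$ and every vertex of $Y^+$ is bound by $X$, then $v$ is bound by $X$.

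Consider paths $(z_0,\dots,z_k)$ such that $z_0$ is a line and some $t\in\Gamma(z_0)$ is not bound by $I=\{z_1,\dots,z_k\}$. There is one with $k=1$ by Lemma \ref{trans}, since $K(z_1)$ has finite index in $G_{z_1}$. There is none with $k\geq n$ by Fact \ref{basic}(ii). Fix such a path with $k$ maximal, and fix $t$.

For any path $(y_0,\dots,y_{k+1})$, all neighbours of $y_0$ are bound by $\{y_1,\dots,y_{k+1}\}$. If $y_0$ is a line this is the maximality of $k$, and if $y_0$ is a point it holds because $\Gamma(y_0)$ is finite. Extend our path to $(z_0,\dots,z_{n+1})$. By induction on $j$, every vertex of $\{z_j\}^+$ is bound by $\{z_0,\dots,z_k\}$. So there is a finite set $F\subseteq\Gamma(z_0)\cup I^+$ such that the extended path has a finite orbit under $G_{(F)}$. Set
\[B=(F\cap I^+)\cup I\cup\Gamma(z_1),\qquad C=K(z_0)\cap G_{(B)}.\]
Then $B$ is a finite subset of $I^+$, and $C\leq K(z_0,z_1)\cap G_{(F)}$. Hence $C$ is finite by Fact \ref{basic}(iii). It is normal in $G_{(B)}$, so its centralizer $H$ in $G_{(B)}$ has finite index. Therefore, for every finite $F'\subseteq I^+$, the orbit of $t$ under $H\cap G_{(F')}$ is infinite.

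Choose $u\neq1$ in a point root group $K(z_0,t,\dots)$. We construct $g_1,g_2,\ldots\in H$ inductively. Given $g_1,\dots,g_i$, there are finitely many elements
\[c=[u,g_{\alpha_1},\dots,g_{\alpha_j}],\qquad j\geq0,\quad \alpha_1<\dots<\alpha_j \mbox{ subsets of } \{1,\dots,i\}.\]
Choose $g_{i+1}\in H$ fixing all vertices $v^{c^{-1}}$ which lie in $I^+$, where $v\in B$ and $c$ is one of these elements. As the orbit of $t$ is infinite, we can also arrange that $t^{g_\alpha}\neq t$ for all non-empty $\alpha\subseteq\{1,\dots,i+1\}$.

Let $\alpha_1<\dots<\alpha_{k+1}$ be arbitrary and set $c_j=[u,g_{\alpha_1},\dots,g_{\alpha_j}]\in K(z_0)$. We claim that for $j\leq k$ the element $c_j$ fixes the members of $B$ adjacent to one of $z_1,\dots,z_j$. Assume this for $c_{j-1}$. Then $c_{j-1}$ fixes $z_j$. So for $v\in B\cap\Gamma(z_j)$ we have $v^{c_{j-1}^{-1}}\in I^+$, and $g_{\alpha_j}$ fixes both this vertex and $v$. Hence $c_j$ fixes $v$. It also fixes the members of $B$ fixed by $c_{j-1}$, which proves the claim. Thus $c_k\in C$ and $c_{k+1}=1$.

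For $\alpha\neq\emptyset$ the element $u^{g_\alpha}$ lies in a root group $K(z_0,t^{g_\alpha},\dots)$ with $t^{g_\alpha}\neq t$. So it induces a non-trivial permutation on the finite set $\Gamma(t)$. By Fact \ref{hindman} we may choose $\alpha_1<\dots<\alpha_{k+1}$ so that this permutation is the same for all their non-empty unions. By Lemma \ref{cube}, $u$ is not trivial at $t$, a contradiction. \eop

For a line $L$ let $L\op$ be the graph on the lines opposite $L$ in which two lines are adjacent if they have a common point. Let $Q_L\leq K(L)$ be generated by the root groups of all point roots $(x_0,\dots,x_n)$ with $x_1=L$. For $\ell\in L\op$ and $t\in\Gamma(L)$, the first $n-1$ vertices of the root $(L,t,\dots,y,\ell)$ determine one of these root groups, which we call $U_t(\ell)$. It is transitive on the lines through $y$ that are opposite $L$. Hence the orbit of $\ell$ under $\langle U_t(\ell)\mid t\in\Gamma(L)\rangle$ contains the component of $\ell$ in $L\op$.

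\begin{proposition}
\label{connected}
Let $\Gamma$ be infinite. Then $L\op$ is connected for every line $L$. In particular $Q_L$ is transitive on $L\op$.
\end{proposition}

\proof For even $j$ with $0\leq j\leq n$ we prove:
\begin{quote}
$(P_j)$\quad If $N$ and $w$ are lines at distance $n-j$, then all lines opposite $N$ at distance $j$ from $w$ lie in one component of $N\op$.
\end{quote}
$(P_0)$ is trivial and $(P_n)$ is the assertion. Assume $(P_j)$ with $j\leq n-2$. Suppose that $(P_{j+2})$ fails for $N,w$ and lines $\ell',\ell''$. Choose roots $(N,t,\dots,y',\ell')$ and $(N,t,\dots,y'',\ell'')$ containing $w$ and having the same second vertex $t$. Let $p\neq t$ be a point on $N$. Then $y'$ and $y''$ are opposite $p$.

Let $y$ be any point opposite $p$ and let $L\in\Gamma(p)$. All lines through $y$ but one are opposite $L$, and they lie in a single component $\kappa_L(y)$ of $L\op$. Define
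\[D(y_1,y_2)=\{L\in\Gamma(p)\mid \kappa_L(y_1)\neq\kappa_L(y_2)\}.\]
This is equivariant under $G_p$. If $D(y_1,y_2)$ and $D(y_2,y_3)$ are disjoint, then their union is $D(y_1,y_3)$.

For $L\neq N$ the lines preceding $y'$ and $y''$ on our two roots are opposite $L$ and have distance $j$ from $w$, while $L$ has distance $n-j$ from $w$. So $(P_j)$ gives $D(y',y'')=\{N\}$.

Fix $M\in\Gamma(p)\setminus\{N\}$, and let $U$ be the root group of $(p,M,\dots,y')$. Call $g\in K(M)$ {\em sparse} if $D(y',y'^g)$ is a non-empty finite subset of $\Gamma(p)\setminus\{M\}$. If $b\neq1$ lies in the root group of $(p,M,\dots,y'')$, then $b$ fixes $y''$, so $D(y'',y'^b)=\{N^b\}$. Hence $D(y',y'^b)=\{N,N^b\}$ and $b$ is sparse.

Let $g$ be sparse. Then so is $g^{-1}$; set $S=D(y',y'^{g^{-1}})$. As $U$ is infinite and regular on $\Gamma(p)\setminus\{M\}$, there is $a\in U$ with $S\cap S^{a^{-1}}=\emptyset$. Since $a$ fixes $y'$,
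\[D(y',y'^{[g,a]})=D(y'^{g^{-1}},y'^{g^{-1}a^{-1}})^{ga}=(S\cup S^{a^{-1}})^{ga}.\]
So $[g,a]$ is sparse. By Lemma \ref{descent}(ii), after $n-2$ such steps we reach a sparse element of $U$. This is absurd, as $U$ fixes $y'$. \eop

\section{The Group Induced on a Pencil}

In this section $\Gamma$ is infinite. Fix a point $p$ and set $\Omega=\Gamma(p)$. A bar denotes images in $\ol{G_p}=G_p/K(p)$, which is a permutation group on $\Omega$. For $L\in\Omega$ set $P_L=\ol{K(L)}$. The root group of a root $(p,L,t,\dots)$ is called a {\em root group at $(p,L)$ through $t$}. We prove the following theorem.

\begin{theorem}
\label{pencil}
All root groups at $(p,L)$ induce the same group on $\Omega$.
\end{theorem}

We begin by finding elements which centralize several of these groups at once.

\begin{proposition}
\label{central}
Let $L\in\Omega$.
\begin{itemize}
\item[(i)] If $U$ and $U'$ are root groups at $(p,L)$, then a non-trivial element of $P_L$ centralizes both $\ol U$ and $\ol{U'}$.
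\item[(ii)] For every $\delta\in G_p\cap G_L$ there is a point $t\neq p$ on $L$ with the following property. If $U$ is a root group at $(p,L)$ through $t$, then a non-trivial element of $P_L$ centralizes $\ol U$, $\ol{U^\delta}$ and $\ol{U^{\delta^2}}$.
\end{itemize}
\end{proposition}

By Lemma \ref{trans} and Proposition \ref{connected}, $G$ is transitive on line roots. So their root groups are either all non-trivial or all trivial. The next two lemmas deal with these cases.

\begin{lemma}
Proposition \ref{central} holds if the root groups of line roots are non-trivial.
\end{lemma}

\proof We first show that these groups are infinite. Suppose they are finite, and let $M\in\Omega\setminus\{L\}$. The group $Q_M$ is transitive on the roots $(M,p,\dots)$ and is trivial at $M$. So the root groups of these roots all induce the same finite group on $\Gamma(M)$.

Take $w\neq1$ in the root group of a root $(L,p,M,\dots)$, and take a proper sequence $(a_i)$ in a root group at $(p,L)$. For $\alpha\neq\emptyset$ the element $w^{a_\alpha}$ lies in the root group of a root $(M,p,M^{a_\alpha},\dots)$. Hence it induces one of finitely many non-trivial permutations on $\Gamma(M)$. By Fact \ref{hindman} and Lemmas \ref{descent}(i) and \ref{cube}, $w$ is not trivial at $M$. This is a contradiction.

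Now choose a root $(L,q,\dots)$ with $q\neq p$ and a proper sequence $(w_i)$ in its root group. For $\alpha\neq\emptyset$ let $t_\alpha=p^{w_\alpha^{-1}}$, a point of $L$ different from $p$. For $t\in\Gamma(L)$ set $E(t)=K(L,t)$, which is normal in $K(L)$. By Fact \ref{hindman} and compactness there is an $m$ such that every colouring $\chi$ of the non-empty subsets of $\{1,\dots,m\}$ with the colours $0,1,2$ is constant on the non-empty unions of some $\alpha_1<\dots<\alpha_{n-1}$. We claim that for every such $\chi$
\begin{equation}
\label{inter}
\bigcap_\alpha E\big(t_\alpha^{\,\delta^{\chi(\alpha)}}\big)\leq K(p).
\end{equation}
Let $g$ lie in the intersection, let $i$ be the colour of the unions, and set $h=g^{\delta^{-i}}\in K(L)$. For each of the unions $\alpha$, the element $h^{w_\alpha}$ is trivial at $p$. Also $[h,w_{\alpha_1},\dots,w_{\alpha_{n-1}}]=1$ by Lemma \ref{descent}(i). By Lemma \ref{cube}, $h$ is trivial at $p$, and so is $g$.

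List the non-trivial normal subgroups $\ol{E(t_\alpha)}\;\ol{E(t_\alpha^\delta)}\;\ol{E(t_\alpha^{\delta^2})}$ of $P_L$ as $B_1,\dots,B_k$, one for each non-empty $\alpha\subseteq\{1,\dots,m\}$. Commutators distribute over products of normal subgroups, and a commutator of normal subgroups of $K(L)$ lies in their intersection. So (\ref{inter}) gives $[B_1,\dots,B_k]=1$. If $j$ is minimal with $[B_1,\dots,B_j]=1$, then $[B_1,\dots,B_{j-1}]$ is non-trivial and centralizes $B_j$. Since a root group at $(p,L)$ through $t$ lies in $E(t)$, this proves (ii).

By Lemma \ref{trans} it follows that $C_{P_L}(\ol{E(t)})\neq1$ for every point $t\neq p$ on $L$. To prove (i), choose $t$ with $U\leq E(t)$ and let $Z$ be this centralizer. It is normal in $P_L$. By Lemma \ref{descent}(ii) and (iv), the series $Z\geq[Z,\ol{U'}]\geq[Z,\ol{U'},\ol{U'}]\geq\cdots$ reaches $1$. Its last non-trivial term centralizes $\ol U$ and $\ol{U'}$. \eop

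\begin{lemma}
Suppose that the root groups of line roots are trivial. If $U_1,U_2,U_3$ are root groups at $(p,L)$, then $J=\langle\ol{U_1},\ol{U_2},\ol{U_3}\rangle$ has a non-trivial centre. In particular Proposition \ref{central} holds.
\end{lemma}

\proof Let $t\neq p$ be a point on $L$. Let $D_t$ be the group of elements trivial at $t$ and at all lines through $t$. It is normal in $G_t$, and it is a normal subgroup of $K(L)$. By Lemma \ref{side} it contains all root groups at $(p,L)$ through $t$. For a point $r$ at distance $2$ from $t$ set $D_{t,r}=D_t\cap K(r)$, which is normal in $D_t$.

For $y$ opposite $t$ let $T(y)=\{y_M\mid M\in\Gamma(t)\}$. For $r\in T(y)$ let $A_r$ be the root group of the root from $t$ through $r$ to $y$. It normalizes $D_t$, is trivial at $r$, and is regular on $T(y)\setminus\{r\}$. We need three observations.

\smallskip
(a) {\em If $r,r_1,r_2\in T(y)$ and $r_1\neq r_2$, then $D_{t,r}\leq D_{t,r_1}D_{t,r_2}$.} We may assume $r\neq r_1$. Choose $a\in A_{r_1}$ with $r^a=r_2$. For $g\in D_{t,r}$ we have $g^a\in D_{t,r_2}$ and $[g,a]\in D_{t,r_1}$.

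\smallskip
(b) {\em If $r$ is not on $L$, then $\ol{D_{t,r}}$ is nilpotent.} Choose $y$ with $p,r\in T(y)$. Conjugating by $A_p\leq K(p)$ shows that $\ol{D_{t,s}}=\ol{D_{t,r}}$ for all $s\in T(y)\setminus\{p\}$. Let $a_1,\dots,a_{n-1}$ be a proper sequence in $A_r$. By Lemmas \ref{descent}(i) and \ref{cube}, the intersection of the groups $D_{t,s}$ with $s=p^{a_\alpha^{-1}}$, $\alpha\neq\emptyset$, lies in $K(p)$. Hence so does their iterated commutator, whose image is a term of the lower central series of $\ol{D_{t,r}}$.

\smallskip
(c) {\em Let $r$ be not on $L$, and let $U$ be any root group at $(p,L)$. Then there are $r_1,r_2$ not on $L$ such that all $U$-conjugates of $D_{t,r}$ lie in $D_{t,r_1}D_{t,r_2}$.} If $U$ goes through $t$, then it lies in $D_t$ and normalizes $D_{t,r}$. Otherwise write $U=K(L,x_2,\dots,x_{n-1})$ with $x_2\neq t$. The line joining $t$ and $r$ is opposite $x_{n-1}$. So there is a point $y$ on $x_{n-1}$ which is opposite $t$ and has $r\in T(y)$. As $U$ fixes $t$ and $y$, it permutes $T(y)$, and (a) applies.

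\smallskip
Call a finite product of groups $\ol{D_{t,r}}$, with $r$ not on $L$, a {\em $t$-product}. By (b) and Fitting's theorem it is a nilpotent normal subgroup of $\ol{D_t}$. Let $U_i$ go through $t_i$, and set $E_i=\ol{D_{t_i}}$. Then $E_i$ is normal in $P_L$. Moreover $\ol{U_i}$ lies in the $t_i$-product $N_i^0=\ol{D_{t_i,r}}$, where $r$ is the point following $t_i$ on the root. Applying (c) twice, we find a $t_i$-product $N_i$ containing $x$, $[x,u]$ and $[x,u,u']$ for all $x\in N_i^0$ and all $u,u'\in\ol{U_1}\cup\ol{U_2}\cup\ol{U_3}$.

A {\em word of type $I$} is a commutator $[u_1,\dots,u_k]$ with $k\geq1$, $u_h\in\ol{U_{i_h}}$ and $\{i_1,\dots,i_k\}=I$. It lies in $E_i$ for every $i\in I$. It also lies in $N_i$ for some $i\in I$. To see this, let $h$ be the last position whose index has occurred earlier, or $h=1$ if there is none. Then $[u_1,\dots,u_h]\in N_{i_h}^0$, and at most two entries follow.

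For $\emptyset\neq I\subseteq\{1,2,3\}$ let $J_I$ be generated by the words whose type contains $I$. It is normal in $J$ and lies in $E_i$ for all $i\in I$. Hence
\[X_I=\prod_{i\in I}(N_i\cap J_I)\]
is a nilpotent normal subgroup of $J_I$, and it contains all words of type $I$. List the seven sets as $I_1,\dots,I_7$ in order of non-increasing size. Set $H_0=1$ and $H_s=J_{I_1}\cdots J_{I_s}$. Then $H_s=H_{s-1}X_{I_s}$ and $H_7=J$.

We show by induction that $C_J(H_s)\neq1$; this is clear for $s=0$. Assume that $C=C_J(H_{s-1})\neq1$, and write $I=I_s$. The group $C$ is normal in $J$. Since $[J,X_I]\leq J_I$ and $[J_I,X_I]\leq X_I$, and since $X_I$ is nilpotent, the series $C\geq[C,X_I]\geq[C,X_I,X_I]\geq\cdots$ reaches $1$. Its last non-trivial term centralizes $H_s$. For $s=7$ we get $Z(J)\neq1$. \eop

\begin{proposition}
\label{kernel}
$K(p)$ is transitive on $\Gamma(L)\setminus\{p\}$ for every $L\in\Omega$.
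\end{proposition}

\proof For $x\in\Omega$ let $\Lambda_x$ be the set of $K(p)$-orbits on $\Gamma(x)\setminus\{p\}$. The group $\ol{G_p}$ acts on the disjoint union of these sets, and $P_x$ acts trivially on $\Lambda_x$. Suppose that the sets $\Lambda_x$ have more than one element.

For $y$ opposite $p$ let $\tau_y(x)\in\Lambda_x$ be the orbit of $y_x$. Let $U(y,L)\leq P_L$ be the image of the root group of $(p,L,\dots,y)$. It is regular on $\Omega\setminus\{L\}$, and
\[\tau_y(x)^k=\tau_y(x^k)\qquad\mbox{for all } k\in U(y,L).\]
Let $S(y,L)$ be the centralizer of $U(y,L)$ in $P_L$. It acts freely on $\Omega\setminus\{L\}$ and is isomorphic to a subgroup of $U(y,L)$. So $U(y,L)S(y,L)$ is nilpotent by Lemma \ref{descent}(iv). For $M\in\Omega\setminus\{L\}$ let $H(y,L,M)$ be the stabilizer of $M$ in this product, and let $A_M$ be the group which it induces on $\Lambda_M$.

Given $M$, the group $H(y,L,M)$ is determined by the last line of the root $(p,L,\dots,y)$, and this line is opposite $M$. The group $Q_M$ is transitive on $M\op$, fixes $p$, and acts trivially on $\Lambda_M$. Hence $A_M$ does not depend on $y$ or $L$. In particular $A_M^g=A_{M^g}$ for all $g\in\ol{G_p}$.

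Now fix distinct $L,M\in\Omega$ and a path $(p,M,\dots,\ell)$ of length $n-1$. Let $Y$ be the set of points on $\ell$ opposite $p$. As $\ell$ is opposite $L$, the map $y\mapsto y_L$ is a bijection from $Y$ onto $\Gamma(L)\setminus\{p\}$. The orbit $\lambda=\tau_y(M)$ and the group $V=U(y,M)$ are the same for all $y\in Y$.

\smallskip
{\em Step 1: $A_L$ is transitive on $\Lambda_L$.} Let $y,y'\in Y$. By Proposition \ref{central}(i) there is $z\neq1$ in $S(y,L)\cap S(y',L)$. Set $x=M^z\neq M$, and choose $k\in U(y,L)$ with $M^k=x$. Then $z^{-1}k\in H(y,L,x)$ maps $\lambda^z$ to $\tau_y(x)$. The same holds for $y'$, so $\tau_y(x)$ and $\tau_{y'}(x)$ lie in one $A_x$-orbit. Applying the element of $V$ which maps $x$ to $L$, we see that $\tau_y(L)$ and $\tau_{y'}(L)$ lie in one $A_L$-orbit.

\smallskip
{\em Step 2: reduction to regular abelian groups.} No proper subgroup of a nilpotent group supplements its derived subgroup. So $A_x'$ is intransitive on $\Lambda_x$. Replace each $\Lambda_x$ by the set of $A_x'$-orbits, and replace $A_x$, $\tau_y$ and $\lambda$ by their images. All the properties above are preserved, and $A_x$ is now a non-trivial abelian group acting regularly on $\Lambda_x$.

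\smallskip
{\em Step 3: the contradiction.} The group $H(y,M,L)$ is the same for all $y\in Y$. Choose $\delta\in G_p\cap G_L$ whose image lies in this group and induces an element $d\neq1$ of $A_L$. Then $\delta$ fixes $M$, acts trivially on $\Lambda_M$, and normalizes $V$. Take $t$ as in Proposition \ref{central}(ii), and take $y\in Y$ with $y_L=t$. For $i\geq0$ set
\[y_i=y^{\delta^i},\qquad \tau_i=\tau_{y_i},\qquad U_i=U(y_i,L),\qquad S_i=S(y_i,L).\]
Then $S_0\cap S_1\cap S_2\neq1$. Moreover $U(y_i,M)=V$, $\tau_i(M)=\lambda$ and $\tau_{i+1}(L)=\tau_i(L)^d$. For $x\neq M$ let $d_x=d^v\in A_x\setminus\{1\}$, where $v\in V$ maps $L$ to $x$. Then
\begin{equation}
\label{shift}
\tau_{i+1}(x)=\tau_i(x)^{d_x}\qquad\mbox{for all } i.
\end{equation}

For $z\in S_i$ take $k\in U_i$ with $M^k=M^z$, and let $f_i(z)\in A_M$ be the permutation induced by $kz^{-1}\in H(y_i,L,M)$. It is determined by
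\[\lambda^{f_i(z)}=\tau_i(M^z)^{z^{-1}}.\]
Since $(kz^{-1})(k'z'^{-1})=kk'(z'z)^{-1}$ and $A_M$ is abelian, $f_i$ is a homomorphism. Since $\delta$ acts trivially on $\Lambda_M$,
\begin{equation}
\label{conj}
f_{i+1}(z^\delta)=f_i(z)\qquad\mbox{for } z\in S_i.
\end{equation}
If $1\neq z\in S_i\cap S_{i+1}$, then $M^z\neq M$, and (\ref{shift}) gives
\begin{equation}
\label{diff}
f_{i+1}(z)=f_i(z)\,e(z),\qquad\mbox{where } e(z)=(d_{M^z})^{z^{-1}}\in A_M\setminus\{1\}.
\end{equation}
Note that $e(z)$ does not depend on $i$.

Now let $1\neq z\in S_0\cap S_1\cap S_2$, and set $w=z^{-1}z^\delta\in S_1\cap S_2$. By (\ref{conj}) and (\ref{diff}),
\[f_i(w)=f_i(z)^{-1}f_{i-1}(z)=e(z)^{-1}\qquad\mbox{for } i=1,2.\]
So $w\neq1$ and $f_1(w)=f_2(w)$. This contradicts (\ref{diff}) applied to $w$. \eop

\noindent{\it Proof of Theorem \ref{pencil}.} Let $U$ and $U'$ be root groups at $(p,L)$. By Proposition \ref{kernel} we may conjugate $U'$ by an element of $K(p)$ so that both groups go through the same point $t$. This does not change $\ol{U'}$. Then $U=U_t(\ell)$ and $U'=U_t(\ell')$ for some $\ell,\ell'\in L\op$, so they are conjugate under $Q_L$ by Proposition \ref{connected}.

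Each of the root groups generating $Q_L$ is either trivial at $p$ or a root group at $(p,L)$. Hence $\ol{Q_L}$ is the normal closure of $\ol U$ in $\ol{Q_L}$. But $\ol U$ is subnormal in $\ol{Q_L}$ by Lemma \ref{descent}(iii). Therefore $\ol U=\ol{Q_L}$. \eop

\begin{corollary}
\label{regular}
Let $L$ be a line and $q$ a point on $L$.
\begin{itemize}
\item[(i)] An element of $Q_L$ which fixes a line $N\neq L$ through $q$ is trivial at $q$.
\item[(ii)] $Q_L$ is regular on $L\op$, and $Q_L=\langle U_t(\ell)\mid t\in\Gamma(L)\rangle$ for every $\ell\in L\op$.
\item[(iii)] $K(L,q)\leq Q_L$.
\end{itemize}
\end{corollary}

\proof By Theorem \ref{pencil}, $Q_L$ induces a regular group on $\Gamma(q)\setminus\{L\}$. This is (i).

An element of $Q_L$ fixing $\ell\in L\op$ fixes all roots from $L$ to $\ell$. It is the identity by (i) and Fact \ref{basic}(iii). As the subgroup in (ii) is already transitive on $L\op$, (ii) follows.

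Let $g\in K(L,q)$, and choose $h\in Q_L$ such that $gh$ fixes $\ell$. Then $h$ fixes the line through $q$ nearest to $\ell$, so $h$ is trivial at $q$ by (i). Hence $gh=1$ by Fact \ref{basic}(iii). \eop

\section{Proof of Theorem \ref{main}}

We first construct the root groups of the line roots when $\Gamma$ is infinite. For a line root $\rho=(x_1,\dots,x_{n+1})$ let $V(\rho)$ be the pointwise stabilizer of $\rho$ in $Q_{x_3}$. By Corollary \ref{regular}(i) it is trivial at $x_2$, $x_3$ and $x_4$. By Corollary \ref{regular}(iii) it contains the root group of $\rho$.

\begin{lemma}
\label{vee}
Let $\Gamma$ be infinite. Then $V(\rho)$ is regular on $\Gamma(x_1)\setminus\{x_2\}$, and the group which it induces on $\Gamma(x_1)$ depends only on $x_1$ and $x_2$.
\end{lemma}

\proof The points of $\Gamma(x_1)\setminus\{x_2\}$ correspond to the apartments containing $\rho$. Let $\Sigma$ and $\Sigma'$ be two of these, and let $\ell$ and $\ell'$ be their lines opposite $x_3$. There is a unique $g\in Q_{x_3}$ with $\ell^g=\ell'$. It fixes $x_2$ and $x_4$, and it maps the geodesics from these points to $\ell$ onto the geodesics to $\ell'$. So $g\in V(\rho)$ and $\Sigma^g=\Sigma'$.

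The second claim holds because $Q_{x_1}$ is trivial at $x_1$ and transitive on the roots $(x_1,x_2,\dots)$. \eop

\begin{lemma}
\label{lines}
Let $\Gamma$ be infinite, let $L$ and $N$ be lines through a point $p$, and let $g\in K(L,p)$. If $g$ fixes a point of $N$ other than $p$, then $g$ is trivial at $N$.
\end{lemma}

\proof For $M\in\Gamma(p)$ let $T_M$ be the group induced on $\Gamma(M)$ by $V(\rho)$, where $\rho$ is any root $(M,p,\dots)$. Let $R$ consist of the elements of $K(p)$ which induce an element of $T_M$ on $\Gamma(M)$ for every $M\in\Gamma(p)$. It is a normal subgroup of $G_p$. By Lemma \ref{vee} it suffices to show that $g\in R$.

Let $\rho=(x_1,p,x_3,\dots)$ be a line root. The group $V(\rho)$ is trivial at $p$ and at $x_3$. So it does not change if $x_1$ is replaced by another line through $p$ different from $x_3$. Hence $V(\rho)\leq R$.

Fix $\ell\in L\op$ and a point $t\neq p$ on $L$. By Lemma \ref{side} we have $U_p(\ell)\leq R$. For $\rho=(L,p,\dots,\ell)$ the group $V(\rho)\leq R$ permutes the groups $U_s(\ell)$ with $s\neq p$ transitively. So $Q_L\leq R\,U_t(\ell)$ by Corollary \ref{regular}(ii). By Corollary \ref{regular}(iii) we can write $g=ru$ with $r\in R$ and $u\in U_t(\ell)$. Then $u$ is trivial at $p$. As $U_t(\ell)$ acts freely on $\Gamma(p)\setminus\{L\}$, we get $u=1$. \eop

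\begin{proposition}
\label{infcase}
If\/ $\Gamma$ is infinite, then $\Gamma$ is Moufang.
\end{proposition}

\proof Let $\rho=(x_1,\dots,x_{n+1})$ be a line root and $g\in V(\rho)$. Suppose that $g$ is trivial at $x_2,\dots,x_j$, where $4\leq j<n$. It fixes $x_{j+2}$. If $x_j$ is a point, then $g$ is trivial at $x_{j+1}$ by Lemma \ref{lines}. If $x_j$ is a line, the same follows from Corollary \ref{regular}(iii) and (i). By induction $g$ lies in the root group of $\rho$. So $\rho$ is Moufang by Lemma \ref{vee}. \eop

The finite case is not new. For completeness we deduce it from the following results.

\begin{fact}[\cite{FH}, \cite{BV}]
\label{finite}
A finite thick generalized $n$-gon with $n\geq5$ has $n=6$ or $n=8$. If its automorphism group is distance-transitive on the points, or dually on the lines, then it is Moufang.
\end{fact}

\begin{lemma}
\label{dist}
If $n=6$ or $n=8$, then $G$ is distance-transitive on the lines.
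\end{lemma}

\proof Let $\Sigma$ be an apartment and $p$ a point of $\Sigma$. The root groups of the two roots of $\Sigma$ starting at $p$ fix the opposite point of $\Sigma$, and they generate a doubly transitive group on $\Gamma(p)$. So $G$ induces the reflection of $\Sigma$ in $p$. These reflections generate a group which is transitive on the lines of $\Sigma$.

Any two apartments are joined by a chain of apartments in which consecutive members share a root. Two apartments sharing a point root are conjugate, and two apartments sharing a line root share a pair of opposite lines. Hence $G$ is transitive on ordered pairs of opposite lines. By Lemma \ref{trans} and the Moufang property of point roots, $G$ is also transitive on the paths of length $4$ starting at a line. This settles $n=6$.

Let $n=8$. The reflections have two orbits on the line roots of $\Sigma$. Reversal interchanges these orbits, and the two roots starting at a given line lie in different orbits. Using chains of apartments as before, we see that every line root is conjugate to a fixed root $\rho$ or to its reverse. If $\rho$ were not conjugate to its reverse, then any two distinct roots from a line to a given opposite line would be non-conjugate, since they form an apartment. This is impossible, as there are at least three such roots. So $G$ is transitive on line roots, and the claim follows. \eop

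\noindent{\it Proof of Theorem \ref{main}.} For $n=4$ the theorem is due to Tent \cite{T1}. Let $n\geq6$. Interchanging points and lines if necessary, we may assume that all point roots are Moufang. An infinite polygon is then Moufang by Proposition \ref{infcase}, and a finite one by Fact \ref{finite} and Lemma \ref{dist}. \hfill $\Box$

\end{document}
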